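\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\krn}{{\rm ker}\,}
\newcommand{\gr}{{\rm gr}\,}
\newcommand{\LND}{{\rm LND}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title{A nonlinearizable automorphism of order four of affine three-space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an automorphism of finite order of $\A^3_k$, where $k$ is algebraically closed of characteristic zero, need not be linearizable. Three is the least dimension in which this can happen. The examples come from a pair of locally nilpotent derivations which preserve a family of Danielewski surfaces. The paper proves three principal theorems:
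(1) The Leading Form Theorem ({\it Theorem\,\ref{leading}}) restricts the kernels of the locally nilpotent derivations of a twisted family of Danielewski surfaces.
(2) The Nonlinearization Theorem ({\it Theorem\,\ref{main}}) gives a nonlinearizable automorphism of $\A^3_k$ of order $n$ for each $n$ divisible by four. For $n=4$ there is an example defined over $\Q$ whose square is linear.
(3) The Conjugacy Theorem ({\it Theorem\,\ref{conjugacy}}) shows that, over $\C$, there are uncountably many conjugacy classes for each such $n$.
The Leading Form Theorem also yields a nonlinearizable action of the Klein four-group on the smooth affine quadric threefold ({\it Theorem\,\ref{quadric}}).
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Introduction}

We work over an algebraically closed field $k$ of characteristic zero. Kambayashi \cite{Kambayashi} conjectured that every action of a reductive group on affine space is linear in suitable coordinates. The case of finite cyclic groups is one of the problems in Kraft's Bourbaki lecture \cite{Kraft}:
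\begin{quotation}
{\it Is every polynomial automorphism of $\A_k^m$ of finite order conjugate to a linear automorphism?}
\end{quotation}
The answer is positive for $m\le 2$; see \cite{Kambayashi}. This paper shows that it is negative for $m=3$.

The simplest example is the following. Put $t=xy-z^3\in k[x,y,z]$. For $h\in k(t)$, let $E_+(h)$ be the automorphism of $k(x,y,z)$ which fixes $t$ and $x$ and sends $z$ to $z+hx^2$. Let $E_-(h)$ be the one which fixes $t$ and $y$ and sends $z$ to $z+hy^2$. Define:
\begin{equation}\label{first}
\sigma (x,y,z)=(y,-x,-z)\,\, ,\quad
\varphi=E_+\Bigl(\frac{(t+1)^6}{64(t-1)}\Bigr)\circ E_-\Bigl(\frac{1}{t+1}\Bigr)\,\, ,\quad
\tau=\varphi^{-1}\sigma\varphi
\end{equation}
Although $\varphi$ has poles along $t=\pm1$, they cancel in $\tau$, which is an automorphism of $k[x,y,z]$ of order four. We prove that no variable of $k[x,y,z]$ is an eigenvector of $\tau$.

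The paper has three principal results. The Leading Form Theorem ({\it Theorem\,\ref{leading}}) concerns rings such as $\varphi (k[x,y,z])$. It says that, for a suitable degree function, an element killed by a nonzero locally nilpotent derivation has its leading form in $k(t)[x]$ or in $k(t)[y]$. Since $\sigma$ exchanges these two rings, a $\sigma$-eigenvector of this kind must be a polynomial in $t$. This gives the Nonlinearization Theorem ({\it Theorem\,\ref{main}}), which covers every order divisible by four. The Conjugacy Theorem ({\it Theorem\,\ref{conjugacy}}) shows that the set of poles of $\varphi$, up to scaling, is an invariant of the conjugacy class of $\tau$.

The first nonlinearizable reductive actions on $\C^m$ are due to Schwarz \cite{Schwarz}. Masuda, Moser-Jauslin and Petrie \cite{MMP91} found examples for nonabelian finite groups. These examples have $m\ge 4$ and use equivariant vector bundles, a method which gives nothing for abelian groups \cite{MMP96}. Recently, OpenAI \cite{OpenAI} constructed a complex fourfold $X\not\cong\A^4$ with $X\times\A^1\cong\A^5$. Multiplying the second factor by a root of unity gives a nonlinearizable automorphism of finite order in dimension five.

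In dimension three the earlier results are positive. Semisimple actions were linearized by Kraft and Popov \cite{KP}, and $\G_m$-actions by Kaliman, Koras, Makar-Limanov and Russell \cite{KKMR}. Kraft and Russell \cite{KR} extended this to faithful actions of all infinite reductive groups. Lamy and Przytycki \cite{LP} showed that finite groups of tame automorphisms of $\A^3_k$ are linearizable.

Several ingredients of the proof have antecedents. Nagata's automorphism \cite{Nagata} is a polynomial map obtained through conjugation by a map with poles. Kraft and Schwarz \cite{KS} built nonlinear actions by regluing a representation along its one-dimensional quotient. Our base is also a line, but the group acts nontrivially on it. Freudenburg \cite{F21} passes from one ring to another by multiplying a pair of locally nilpotent derivations by rational functions of a common invariant. The automorphisms $E_{\pm}(h)$ are the standard ones of a Danielewski surface \cite{ML90}. Studying locally nilpotent derivations on an associated graded ring is the method of Makar-Limanov and Kaliman \cite{ML96,KML}, and our obstruction is an equivariant version of the invariant of Derksen \cite{Derksen}.

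{\it Section\,\ref{quadrics}} applies the same method to the linearization problem for affine quadrics, which was studied by Doebeli \cite{Doebeli}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Preliminaries}

\subsection{Locally Nilpotent Derivations}\label{LNDs}
We write $K^{[m]}$ for a polynomial ring in $m$ variables over a field $K$. A {\bf variable} of $K^{[m]}$ is a member of some system of $m$ algebra generators. An automorphism of $k^{[m]}$ of finite order is {\bf linearizable} if it is conjugate to a linear one. Equivalently, some system of $m$ generators consists of eigenvectors. Automorphisms always act on rings, and are composed accordingly.

Let $C$ be an integral domain containing $k$, not necessarily finitely generated, and let $\LND(C)$ be its set of locally nilpotent derivations. We use three standard facts, all of which are treated in \cite{F17}.
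\begin{enumerate}
\item Let $\delta\in\LND(C)$ be nonzero and let $L$ be the fraction field of $\krn\delta$. The localization of $C$ at $\krn\delta\setminus\{0\}$ is a polynomial ring $L[s]$, and $\delta=d/ds$ on it.
\item (Vasconcelos) Let $C\subset C'$ be an integral extension of domains. A derivation of $C'$ which restricts to an element of $\LND(C)$ is locally nilpotent.
\item (Rentschler) If $K$ is a field of characteristic zero, the kernel of a nonzero element of $\LND(K^{[2]})$ is $K[\ell]$ for some variable $\ell$.
\end{enumerate}

\subsection{Families of Danielewski Surfaces}\label{families}
Fix an integer $d\ge 2$ and a nonzero polynomial $p\in k[t]$. Set $K=k(t)$ and:
\[
S=k[t,x,y,z]/(xy-z^d-p)\,\, ,\quad A=K\otimes_{k[t]}S
\]
The monomials $x^iy^jz^l$ with $0\le l<d$ form a basis of $S$ over $k[t]$, and of $A$ over $K$. We call it the {\bf standard basis}. For $\lambda\in k$, let $\OO_{\lambda}$ be the localization of $k[t]$ at the prime $(t-\lambda)$. If $B\subset A$ is a $k[t]$-subalgebra, we write $B_{\lambda}=\OO_{\lambda}B$. Since $B$ is torsion free over $k[t]$, we have $B=\bigcap_{\lambda}B_{\lambda}$.

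The Jacobian determinant with $xy-z^d-p$ defines a $K$-bilinear Poisson bracket on $A$, normalized by:
\[
\{x,z\}=x\,\, ,\quad \{z,y\}=y\,\, ,\quad \{x,y\}=dz^{d-1}
\]
The ring $S$ is closed under this bracket, and $D_+=\{x,\cdot\,\}$ and $D_-=\{\,\cdot ,y\}$ belong to $\LND(S)$. For $h\in K$ define $K$-automorphisms of $A$ by:
\[
E_+(h)=\exp (hxD_+)\quad {\rm and}\quad E_-(h)=\exp (hyD_-)
\]
So $E_+(h)$ fixes $x$ and sends $z$ to $z+hx^2$, while $E_-(h)$ fixes $y$ and sends $z$ to $z+hy^2$. They have the following properties.
\begin{enumerate}
\item $E_{\pm}(h+h')=E_{\pm}(h)E_{\pm}(h')$, and $E_{\pm}(h)S_{\lambda}=S_{\lambda}$ if $h\in\OO_{\lambda}$. Consequently, the ring $E_{\pm}(h)S_{\lambda}$ depends only on the class of $h$ modulo $\OO_{\lambda}$.
\item $E_{\pm}(h)$ preserves the bracket, since $hxD_+=\{hx^2/2,\cdot\,\}$ and $hyD_-=\{\,\cdot,hy^2/2\}$.
\item $E_{\pm}(h)$ commutes with the $K$-linear involution $\eta (x,y,z)=(-x,-y,z)$.
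\end{enumerate}

\subsection{The Degree Function}\label{degree}
Give degree $d$ to $x$ and $y$, degree $2$ to $z$, and degree $0$ to $K^*$. The degree of $a\in A$ is the largest degree of a term in its expansion in the standard basis. The associated graded ring is
\[
\gr A=K[x,y,z]/(xy-z^d)=K[b^d,c^d,bc]\subset K[b,c]=K^{[2]}
\]
where $b$ and $c$ have degree one. The {\bf leading form} of $a\in A$ is denoted by $\bar a$, so that $\bar x=b^d$, $\bar y=c^d$ and $\bar z=bc$. Since $\gr A$ is a domain, leading forms are multiplicative. The elements of degree zero are those of $K^*$. Note that $\gr A$ is the ring of invariants of the group $\mu_d$ of $d$-th roots of unity, acting by $(b,c)\mapsto (\omega b,\omega^{-1}c)$.

For a $k[t]$-subalgebra $B\subset A$, the graded ring $\gr B$ of the induced filtration is the subring of $\gr A$ spanned by the leading forms of elements of $B$. Clearing denominators shows that $\OO_{\lambda}\cdot\gr B=\gr B_{\lambda}$.

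\begin{lemma}\label{cone}
Let $\delta\in\LND(\gr A)$ be nonzero and homogeneous. If $d=2$, assume that $\eta\delta\eta=\pm\delta$. Then $\krn\delta$ equals $K[b^d]$ or $K[c^d]$.
\end{lemma}

\begin{proof}
The derivation $\delta$ extends uniquely to $K(b,c)$. The formulas
\[
\delta b=\frac{\delta (b^d)}{d\,b^{d-1}}\quad {\rm and}\quad \delta c=\frac{\delta (bc)-c\,\delta b}{b}
\]
show that $\delta b,\delta c\in K[b^{\pm1},c]$. By symmetry they also lie in $K[b,c^{\pm1}]$, hence in $K[b,c]$. By Vasconcelos' theorem, $\delta$ is locally nilpotent on $K[b,c]$, and it remains homogeneous. By Rentschler's theorem its kernel there is $K[\ell]$ for a variable $\ell$. The kernel is graded, so we may take $\ell$ to be homogeneous, and a homogeneous variable is a linear form.

By uniqueness, the extension commutes with $\mu_d$. So $\ell$ is an eigenvector of $\mu_d$. If $d\ge 3$, the only eigenlines are $Kb$ and $Kc$. If $d=2$, then $\eta$ lifts to $(b,c)\mapsto (\sqrt{-1}\,b,-\sqrt{-1}\,c)$. This lift conjugates $\delta$ to $\pm\delta$, and its only eigenlines are again $Kb$ and $Kc$. Intersecting $K[\ell]$ with $\gr A$ gives the result.
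\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{The Leading Form Theorem}

\subsection{Twisted models}

\begin{definition}\label{twist}
{\rm Let $f,g\in K$, and let $\Lambda_+$ and $\Lambda_-$ be their respective sets of poles in $k$. We call $(f,g)$ a {\bf twisting pair} if
\begin{enumerate}
\item $\Lambda_+$ and $\Lambda_-$ are nonempty and all these poles are simple, and
\item $f$ vanishes to order at least $2d$ at each point of $\Lambda_-$.
\end{enumerate}
The {\bf twisted model} defined by $(f,g)$ is the ring $B=\varphi (S)\subset A$, where $\varphi=E_+(f)E_-(g)$. Its {\bf polar set} is the disjoint union $\Lambda=\Lambda_+\cup\Lambda_-$.}
\end{definition}

Thus, $B\cong S$ as $k[t]$-algebras, $KB=A$, and $B\cap K=k[t]$. The next lemma shows that only one of the two factors of $\varphi$ is visible at each pole.

\begin{lemma}\label{local}
For the twisted model $B$ defined by $(f,g)$:
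\[
B_{\lambda}=\begin{cases} E_+(f)S_{\lambda} & \lambda\in\Lambda_+\\ E_-(g)S_{\lambda} & \lambda\in\Lambda_-\\ S_{\lambda} & \lambda\notin\Lambda\end{cases}
\]
\end{lemma}

\begin{proof}
We have $B_{\lambda}=E_+(f)E_-(g)S_{\lambda}$. The first and third cases follow from property (1) in {\it Section\,\ref{families}}.

Let $\lambda\in\Lambda_-$ and $R=E_-(g)S_{\lambda}$. The ring $R$ is closed under the bracket, and $\epsilon=1/g$ is a uniformizer of $\OO_{\lambda}$. Moreover, $R$ contains $y$, $Z=z+y^2/\epsilon$ and $(Z^d+p)/y$. Expanding
\[
x=\frac{(Z-y^2/\epsilon)^d+p}{y}
\]
shows that $\epsilon^dx\in R$. Since $f\epsilon^{-2d}\in\OO_{\lambda}$, the derivation
\[
fxD_+=(f\epsilon^{-2d})(\epsilon^dx)\{\epsilon^dx,\cdot\,\}
\]
maps $R$ into $R$. Therefore $E_+(f)$ and $E_+(-f)$ do the same, and $E_+(f)R=R$.
\end{proof}

\subsection{Kernels on a twisted model}

\begin{theorem}\label{leading} {\bf (Leading Form Theorem)}
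Let $B$ be a twisted model with polar set $\Lambda$.
\begin{itemize}
\item [{\bf (a)}] The ring $\gr B/(t-\lambda)\gr B$ is nonreduced if and only if $\lambda\in\Lambda$.
\smallskip
\item [{\bf (b)}] Every locally nilpotent derivation of $\gr B$ kills $t$.
\smallskip
\item [{\bf (c)}] Let $D\in\LND(B)$ be nonzero. If $d=2$, assume that $\eta D\eta=\pm D$. Then one of the rings $K[b^d]$ and $K[c^d]$ contains the leading form of every element of $\krn D$.
\end{itemize}
\end{theorem}

The proof rests on a calculation of $\gr B$ at a pole. Set $e=2d-1$.

\begin{lemma}\label{graded}
Suppose that $f\in K$ has a simple pole at $\lambda$. Set $\OO=\OO_{\lambda}$, $\epsilon=1/f$ and $R=E_+(f)S_{\lambda}$. Define $\beta=b^e/\epsilon$ and $\gamma=\epsilon c$ in $K[b,c]$.
\begin{itemize}
\item [{\bf (a)}] $\gr R=T$, where $T=\OO[b,\beta,\gamma]^{\mu_d}$.
\smallskip
\item [{\bf (b)}] The radical of $\epsilon T$ is a prime ideal which does not contain $\beta^d$ and is not equal to $\epsilon T$.
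\end{itemize}
\end{lemma}

\begin{proof}
Since $b^e=\epsilon\beta$, the monomials
\[
b^l\beta^i\gamma^j=\epsilon^{j-i}b^{l+ei}c^j\quad (0\le l<e\, ,\,\, i,j\ge 0)
\]
span $\OO[b,\beta,\gamma]$ over $\OO$. They also form a $K$-basis of $K[b,c]$. The weights of $b,\beta,\gamma$ under $\mu_d$ are $1,-1,-1$. Let $\mathcal{M}$ be the set of these monomials with $l\equiv i+j\pmod d$. Then $\mathcal{M}$ is an $\OO$-basis of $T$ and a $K$-basis of $\gr A$. By pairing factors $b$ with factors $\beta$ or $\gamma$, we can write each $M\in\mathcal{M}$, as a formal monomial, as a product of the following:
\begin{equation}\label{generators}
b^d\,\, ,\quad b\beta\,\, ,\quad b\gamma\,\, ,\quad \beta^i\gamma^{d-i}\quad (0\le i\le d)
\end{equation}

We first lift these elements to $R$. We have $R=\OO[x,Y,Z]$, where $Z=z+x^2/\epsilon$ and $xY=Z^d+p$. Define:
\[
w=\epsilon z=\epsilon Z-x^2\quad {\rm and}\quad Y_i=\frac{Z^iw^{d-i}+\epsilon^{d-i}p}{x}\quad (0\le i\le d)
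\]
Modulo $xR$, the numerator of $Y_i$ is congruent to $\epsilon^{d-i}(Z^d+p)$, hence to $0$. So $Y_i\in R$, and $Y_d=Y$. Since $\deg x^2>\deg z$, the leading forms are:
\[
\bar x=b^d\,\, ,\quad \bar Z=b^{2d}/\epsilon=b\beta\,\, ,\quad \bar w=b\gamma\,\, ,\quad \bar Y_i=\beta^i\gamma^{d-i}
\]
For each $M\in\mathcal{M}$, choose a factorization into the elements (\ref{generators}), and let $\tilde M\in R$ be the corresponding product of $x$, $Z$, $w$ and the $Y_i$. The leading form of $\tilde M$ is $M$. It follows that $T\subseteq\gr R$, and that the elements $\tilde M$ form a $K$-basis of $A$.

We next show that the $\tilde M$ are linearly independent modulo $\epsilon R$. The domain
\[
R/\epsilon R=k[x,Y,Z]/(xY-Z^d-p(\lambda))
\]
has its own degree function, defined as in {\it Section\,\ref{degree}}. Its leading forms lie in $k[u,v]=k^{[2]}$, and those of $x,Y,Z$ are $u^d,v^d,uv$. In this ring:
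\[
w=-x^2\quad {\rm and}\quad Y_i=(-1)^{d-i}Z^ix^{2(d-i)-1}\quad (0\le i<d)
\]
So the residues of $x,Z,w,Y_i$ $(0\le i\le d)$ have leading forms:
\[
u^d\,\, ,\quad uv\,\, ,\quad u(-u^e)\,\, ,\quad v^i(-u^e)^{d-i}
\]
These arise from (\ref{generators}) by the substitution $(b,\beta,\gamma)\mapsto (u,v,-u^e)$. Consequently, for $M=b^l\beta^i\gamma^j$ the residue of $\tilde M$ has leading form $\pm u^{l+ej}v^i$. Since $0\le l<e$, these monomials are distinct, and the independence follows.

Now let $a\in R$ and write $a=\sum a_M\tilde M$ with $a_M\in K$. Suppose that some $a_M\notin\OO$. Multiplying by the least power of $\epsilon$ which clears denominators gives a nontrivial relation among the $\tilde M$ modulo $\epsilon R$, a contradiction. So every $a_M$ lies in $\OO$. The leading form of $a$ is the part of highest degree in $\sum a_MM$, which belongs to $T$. This proves part (a).

The bases above show that $T/\epsilon T$ is a subring of:
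\[
\OO[b,\beta,\gamma]/(\epsilon)=k[b,\beta,\gamma]/(b^e)
\]
Here, $b,\beta,\gamma$ on the right are indeterminates. The nilradical of this ring is the prime ideal $(b)$. It does not contain $\beta^d$, and it contains $b^d$, which is nonzero because $d<e$. This proves part (b).
\end{proof}

We turn to the proof of {\it Theorem\,\ref{leading}}.

\begin{proof}
If $\lambda\notin\Lambda$, then $\gr B_{\lambda}=\OO_{\lambda}[b^d,c^d,bc]$ by {\it Lemma\,\ref{local}}, and its reduction modulo $t-\lambda$ is a domain. If $\lambda\in\Lambda_+$, then $\gr B_{\lambda}$ is the ring $T$ of {\it Lemma\,\ref{graded}}. If $\lambda\in\Lambda_-$, the same description holds after exchanging $x$ with $y$, $b$ with $c$, and $f$ with $g$. Part (a) follows.

For part (b), suppose that $\delta\in\LND(\gr B)$ and $\delta t\ne 0$. As in {\it Section\,\ref{LNDs}}, some localization of $\gr B$ is a polynomial ring $L[s]$ over a field $L\supset k$, and $t$ is a polynomial in $s$ of degree $N\ge 1$.

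Let $\lambda\in\Lambda$, let $\pi\in L[s]$ be an irreducible factor of $t-\lambda$, and let $\nu$ be the $\pi$-adic valuation. We claim that $e$ divides $\nu (t-\lambda)$. By symmetry we may assume that $\lambda\in\Lambda_+$. The discrete valuation ring $L[s]_{(\pi)}$ is a localization of $\gr B$ which contains $\OO_{\lambda}$. It therefore equals $T_{\mathfrak{q}}$ for some prime $\mathfrak{q}$ of $T$, and $\mathfrak{q}$ has height one and contains $\epsilon$. By {\it Lemma\,\ref{graded}(b)}, $\mathfrak{q}$ is the radical of $\epsilon T$, so $\nu (\beta^d)=0$. We obtain:
\[
\epsilon^d\beta^d=(b^d)^e\implies d\,\nu (\epsilon)=e\,\nu (b^d)
\]
Since $\gcd (d,e)=1$ and $\nu(\epsilon)=\nu(t-\lambda)$, the claim is proved.

Choose distinct $\lambda_1,\lambda_2\in\Lambda$. By the claim, $t-\lambda_i\in L^*\cdot P_i^e$, where $P_1,P_2\in L[s]$ are coprime and of degree $N/e$. So $(P_1P_2)^{e-1}$ divides the nonzero polynomial $dt/ds$, and:
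\[
N-1\ge \frac{2(e-1)N}{e}\ge N
\]
This contradiction proves part (b).

For part (c), extend $D$ to a $k$-derivation of $A$. Since $Dh=h'(t)Dt$ for $h\in K$, expansion in the standard basis gives
\[
\deg Da-\deg a\le\max\{\deg Dt,\, \deg Dx-d,\, \deg Dy-d,\, \deg Dz-2\}
\]
for all nonzero $a\in A$. So $\deg Da-\deg a$ attains a largest value $m\in\Z$ on $B\setminus\{0\}$. For $a\in B$ of degree $i$, let $\bar D\bar a$ be the class of $Da$ in the part of $\gr B$ of degree $i+m$. This defines a homogeneous derivation $\bar D$ of $\gr B$. It is nonzero by the choice of $m$, and it is locally nilpotent because $D$ is. It kills $\bar a$ whenever $Da=0$. If $\eta D\eta=\pm D$, then $\eta\bar D\eta=\pm\bar D$.

By part (b), $\bar Dt=0$. Therefore, $\bar D$ extends to a homogeneous locally nilpotent derivation of $K\cdot\gr B=\gr A$, and part (c) follows from {\it Lemma\,\ref{cone}}.
\end{proof}

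\begin{corollary}\label{eigen}
Let $B$ be a twisted model. Let $\sigma$ be a $k$-automorphism of $A$ such that $\sigma K=K$, $\sigma x\in k^*y$, $\sigma y\in k^*x$ and $\sigma z\in k^*z$. If $D$ is as in Theorem\,\ref{leading}(c), then every eigenvector of $\sigma$ in $\krn D$ belongs to $k[t]$.
\end{corollary}

\begin{proof}
The automorphism $\sigma$ preserves degrees, and on $\gr A$ it exchanges $K[b^d]$ and $K[c^d]$. If $a\in\krn D$ is an eigenvector, then so is $\bar a$. Since $\bar a$ lies in one of these two rings, it lies in their intersection $K$. So $\deg a=0$ and $a\in B\cap K=k[t]$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{The Nonlinearization Theorem}\label{cyclic}

Let $n=4r$ with $r\ge 1$, and let $\zeta\in k$ be a primitive $2r$-th root of unity. In this section and the next we take $d=2r+1\ge 3$ and $p=t$. Then:
\[
S=k[x,y,z]=k^{[3]}\quad {\rm and}\quad t=xy-z^d
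\]
Define a linear automorphism of $S$ by:
\[
\sigma (x,y,z)=(y,\zeta x,\zeta z)
\]
Its odd powers exchange the lines $kx$ and $ky$, and $\sigma^2(x,y,z)=(\zeta x,\zeta y,\zeta^2z)$. So $\sigma$ has order $n$. We have $\sigma t=\zeta t$ and $\sigma (t^r)=-t^r$, and $\sigma$ extends to $A$.

A nonconstant polynomial $Q\in k[s]$ is {\bf admissible} if it is squarefree and coprime to $Q(-s)$. In this case $Q(0)\ne 0$, so $Q(t^r)$ and $Q(-t^r)$ are squarefree and coprime. Choose $q\in k[t]$ with
\[
q\equiv 1\pmod{Q(t^r)}\quad {\rm and}\quad q\equiv 0\pmod{Q(-t^r)^{2d}}
\]
and set:
\[
f=\frac{q}{Q(t^r)}\,\, ,\quad g=\frac{\zeta^{-1}}{Q(-t^r)}\,\, ,\quad \varphi=E_+(f)E_-(g)\,\, ,\quad \tau_Q=\varphi^{-1}\sigma\varphi
\]
Then $(f,g)$ is a twisting pair. Its polar set $\Lambda_Q$ is the set of roots of $Q(t^r)Q(-t^r)$. By {\it Lemma\,\ref{local}}, the twisted model $\varphi(S)$ does not depend on the choice of $q$.

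\begin{theorem}\label{main} {\bf (Nonlinearization Theorem)}
Let $n=4r$ and let $Q$ be admissible.
\begin{itemize}
\item [{\bf (a)}] $\tau_Q$ restricts to an automorphism of $k[x,y,z]$ of order $n$.
\smallskip
\item [{\bf (b)}] An eigenvector of $\tau_Q$ which is killed by a nonzero locally nilpotent derivation of $k[x,y,z]$ belongs to $k[xy-z^d]$.
\smallskip
\item [{\bf (c)}] No variable of $k[x,y,z]$ is an eigenvector of $\tau_Q$. In particular, $\tau_Q$ is not linearizable.
\end{itemize}
\end{theorem}

\begin{proof}
Let $B=\varphi (S)$. For part (a) we must show that $\sigma B=B$. For all $h\in K$ we have:
\begin{equation}\label{swap}
\sigma E_+(h)\sigma^{-1}=E_-(\zeta^{-1}\sigma (h))\quad {\rm and}\quad \sigma E_-(h)\sigma^{-1}=E_+(\zeta\sigma (h))
\end{equation}
Indeed, $\sigma E_+(h)\sigma^{-1}$ fixes $t$ and $y$, and it sends $z$ to $z+\zeta^{-1}\sigma (h)y^2$. Likewise, $\sigma E_-(h)\sigma^{-1}$ fixes $t$ and $x$, and it sends $z$ to $z+\zeta^{-1}\sigma (h)(\zeta x)^2$. In addition, since $f-1/Q(t^r)\in k[t]$ and $\sigma(t^r)=-t^r$:
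\begin{equation}\label{polar}
\zeta^{-1}\sigma (f)-g\in k[t]\quad {\rm and}\quad \zeta\sigma (g)-f\in k[t]
\end{equation}

Given $\lambda\in k$, set $\lambda'=\zeta^{-1}\lambda$, so that $\sigma S_{\lambda}=S_{\lambda'}$. The map $\lambda\mapsto\lambda'$ exchanges $\Lambda_+$ and $\Lambda_-$. Combining (\ref{swap}), (\ref{polar}) and {\it Lemma\,\ref{local}} gives:
\begin{eqnarray*}
\lambda\in\Lambda_+ &\implies& \sigma B_{\lambda}=E_-(\zeta^{-1}\sigma (f))S_{\lambda'}=E_-(g)S_{\lambda'}=B_{\lambda'}\\
\lambda\in\Lambda_- &\implies& \sigma B_{\lambda}=E_+(\zeta\sigma (g))S_{\lambda'}=E_+(f)S_{\lambda'}=B_{\lambda'}\\
\lambda\notin\Lambda_Q &\implies& \sigma B_{\lambda}=S_{\lambda'}=B_{\lambda'}
\end{eqnarray*}
Intersecting over all $\lambda$ shows that $\sigma B=B$. This proves part (a).

The isomorphism $\varphi :S\to B$ transforms $\tau_Q$ into $\sigma$. Since $d\ge 3$, {\it Corollary\,\ref{eigen}} applies to every nonzero element of $\LND(B)$. This proves part (b).

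Every variable is killed by a partial derivative in a suitable system of coordinates. By part (b), a variable which is an eigenvector is a polynomial in $xy-z^d$. The differential of such a polynomial vanishes at the origin, whereas the differential of a variable vanishes nowhere. This proves part (c).
\end{proof}

\begin{example}
{\rm Take $r=1$, $Q=s-1$ and $q=(t+1)^6/64$. Then $\zeta=-1$, $d=3$ and $g=1/(t+1)$, so $\tau_Q$ is the automorphism $\tau$ of (\ref{first}). Since $\sigma^2=\eta$ commutes with $\varphi$, we have $\tau^2(x,y,z)=(-x,-y,z)$. The formulas for $\sigma$ and $\varphi$ have rational coefficients. So $\tau$ is an automorphism of $\Q[x,y,z]$, and it is not linearizable over any field of characteristic zero.}
\end{example}

\begin{corollary}
Let $Q$ be admissible.
\begin{itemize}
\item [{\bf (a)}] $\tau_Q$ does not normalize any nontrivial $\G_a$-action on $\A_k^3$.
\item [{\bf (b)}] $\tau_Q$ is not conjugate to a tame automorphism.
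\end{itemize}
\end{corollary}

\begin{proof}
The ring of invariants of a normalized $\G_a$-action is $\tau_Q$-stable, hence is spanned by eigenvectors. By {\it Theorem\,\ref{main}(b)} it lies in $k[t]$. This is impossible, since it has transcendence degree two. Part (b) follows from the theorem of Lamy and Przytycki \cite{LP} that every finite group of tame automorphisms of $\A_k^3$ is conjugate to a linear group.
\end{proof}

\begin{remark}
{\rm The factor four enters as follows. We need each power of $\sigma$ which exchanges the lines $kx$ and $ky$ to move the poles, because the two rings $E_{\pm}(h)S_{\lambda}$ are used at different points. So $\zeta$ must have even order. The order of $\sigma$ is twice that of $\zeta$.}
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{The Conjugacy Theorem}

\begin{theorem}\label{conjugacy} {\bf (Conjugacy Theorem)}
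Fix $n=4r$, and let $Q_1$ and $Q_2$ be admissible. If $\tau_{Q_1}$ and $\tau_{Q_2}$ are conjugate in ${\rm Aut}_k(k[x,y,z])$, then $\Lambda_{Q_1}=\alpha\Lambda_{Q_2}$ for some $\alpha\in k^*$.
\end{theorem}

\begin{proof}
Let $B$ and $B'$ be the twisted models for $Q_1$ and $Q_2$. By hypothesis there is a $k$-algebra isomorphism $\psi :B\to B'$ which commutes with $\sigma$.

The element $t$ is an eigenvector of $\sigma$, and it is killed by $\varphi D_+\varphi^{-1}\in\LND(B)$. By {\it Corollary\,\ref{eigen}}, $\psi (t)\in k[t]$. In the same way $\psi^{-1}(t)\in k[t]$, so $\psi (t)$ has degree one in $t$. Since it is an eigenvector with eigenvalue $\zeta\ne 1$, we get $\psi (t)=\alpha t$ for some $\alpha\in k^*$. Therefore, $\psi$ extends to an automorphism of $A$ which preserves $K$ and commutes with $\sigma$.

Since $B$ is finitely generated, there is a nonzero $h\in k[t]$ with $hx\in B$ and $hD_+(B)\subset B$. So $\psi (hx)$ is killed by a nonzero element of $\LND(B')$. By the Leading Form Theorem, the leading form of $\psi (x)$ lies in $K^*b^{dm}$ or in $K^*c^{dm}$ for some $m$. Here $m\ge 1$, because $\psi(x)\notin K$. The leading form of $\psi (y)=\sigma\psi (x)$ lies in the other of these two sets. The equation
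\[
\psi (z)^d=\psi (x)\psi (y)-\alpha t
\]
then shows that the leading form of $\psi (z)$ lies in $K^*(bc)^m$.

Up to a factor in $K^*$ and a possible exchange of $b$ and $c$, the leading form of $\psi (x^iy^jz^l)$ is thus $(b^{di+l}c^{dj+l})^m$. For $0\le l<d$ these monomials are distinct. It follows that $\deg\psi (a)=m\deg a$ for all $a\in A$. Since $\psi$ is surjective and the least positive degree in $A$ is $2$, we have $m=1$.

So $\psi$ induces an isomorphism $\gr B\to\gr B'$ which sends $t$ to $\alpha t$. By {\it Theorem\,\ref{leading}(a)}, $\lambda\in\Lambda_{Q_1}$ if and only if $\alpha^{-1}\lambda\in\Lambda_{Q_2}$.
\end{proof}

\begin{corollary}
For each positive integer $n$ divisible by four, the automorphisms of $\C^3$ of order $n$ form uncountably many conjugacy classes.
\end{corollary}

\begin{proof}
For $a\in\C\setminus\{0,\pm1\}$, the polynomial $Q=(s-1)(s-a)$ is admissible. The $2r$-th powers of the elements of $\Lambda_Q$ are $1$ and $a^2$. By the Conjugacy Theorem, the class of $\tau_Q$ determines the set $\{a^2,a^{-2}\}$.
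\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{An Application to the Affine Quadric}\label{quadrics}

Let $X\subset\A_k^4$ be the quadric $u_0^2+u_1^2+u_2^2+u_3^2=1$, which is the underlying variety of $SL_2(k)$. As in \cite{Doebeli}, an action on $X$ is called {\bf linearizable} if it is conjugate in ${\rm Aut}(X)$ to an action by orthogonal matrices. Bisi, Furter and Lamy \cite{BFL} proved that finite groups of tame automorphisms of $X$ are linearizable over $\C$. The tameness hypothesis cannot be removed.

\begin{theorem}\label{quadric}
The Klein four-group has a nonlinearizable action on $X$.
\end{theorem}

\begin{proof}
Take $d=2$ and $p=t^2-1$, so that $S\cong k[X]$. Define $\sigma (t,x,y,z)=(-t,y,x,z)$. Then $G=\langle\sigma,\eta\rangle$ is a Klein four-group, and $\sigma E_{\pm}(h)\sigma^{-1}=E_{\mp}(\sigma (h))$. Let $B\cong k[X]$ be the twisted model defined by:
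\[
f=\frac{(t+2)^4}{256(t-2)}\quad {\rm and}\quad g=-\frac{1}{t+2}
\]
Both $\sigma (f)-g$ and $\sigma (g)-f$ lie in $k[t]$. As in the proof of {\it Theorem\,\ref{main}(a)}, it follows that $\sigma B=B$. Since $\eta$ commutes with $\varphi$, the group $G$ acts on $B$.

The rings $B$ and $S$ have the same localization at $t=0$. So $(t,x,y,z)=(0,0,0,1)$ is a fixed point of ${\rm Spec}(B)$. Its cotangent space has basis $t,\, x+y,\, x-y$, and is the sum of the three nontrivial characters of $G$.

Suppose that the action is linearizable. The ambient orthogonal representation is the sum of the line through the fixed point and the tangent space there. It is thus the sum of the four characters of $G$, and their eigenlines are mutually orthogonal. So we can write
\[
B=k[u_0,u_1,u_2,u_3]/(u_0^2+u_1^2+u_2^2+u_3^2-1)
\]
where each $u_i$ is an eigenvector of $G$, and $\eta$ fixes $u_0,u_1$ and negates $u_2,u_3$. Set $v_{\pm}=u_2\pm\sqrt{-1}\,u_3$, and define $D\in\LND(B)$ by:
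\[
Du_0=Dv_+=0\,\, ,\quad Du_1=v_+\,\, ,\quad Dv_-=-2u_1
\]
Then $\eta D\eta=-D$, and {\it Corollary\,\ref{eigen}} gives $u_0\in k[t]$. Exchanging $u_0$ and $u_1$ gives $u_1\in k[t]$. But $u_0$ and $u_1$ are algebraically independent, a contradiction.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Further Directions}

\subsection{Stable linearization}
{\it Lemma\,\ref{cone}} has no direct analogue once a variable is adjoined, since the new partial derivative kills all of $\gr A$.

\begin{question}
{\rm Is $\tau_Q\times {\rm id}$ linearizable on $\A_k^3\times\A_k^m$ for some $m\ge 1$?}
\end{question}

\subsection{Holomorphic linearization}
The map $\varphi$ conjugates $\tau_Q$ to a linear map on an invariant Zariski neighborhood of the origin. Our obstruction to a global linearization uses degrees, and so it is purely algebraic.

\begin{question}
{\rm Is the automorphism (\ref{first}) conjugate to a linear map by a holomorphic automorphism of $\C^3$?}
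\end{question}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\end{document}
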